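\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\HF}{\widehat{\mathit{HF}}}
\newcommand{\xican}{\xi_{\mathrm{can}}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title{Floer simple knots, rational curves and lens space surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every knot in $S^3$ with an integral lens space surgery is the singularity of a symplectic rational curve in a rational surface, and that the complement of a neighborhood of this curve is a linear plumbing. The result comes from a general construction: if a rational open book and its mirror both support fillable contact structures, then any two such fillings embed disjointly in a ruled rational surface. Using a holomorphic section of the ruling, we prove that a fibered Floer simple knot in a lens space is simple whenever it lies in one of an explicit collection of homology classes. The Berge conjecture itself is not proved here.
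\end{abstract}

\section{Introduction}

Knot Floer homology places strong restrictions on the monodromy of an L-space knot. In genus two, Farber--Reinoso--Wang \cite{FRW} turned these restrictions into a classification: the only such knot is $T(2,5)$. In higher genus no classification is known, even for the L-space knots of greatest interest, those with a lens space surgery. The Berge conjecture predicts that these are exactly the doubly primitive knots. Greene \cite{Gre13} proved that each of them has the knot Floer homology of a Berge knot. The conjecture is known for slopes at least $4g-1$ \cite{Bak06}, for tunnel number one \cite{LMP}, and in genus at most five \cite{SS} (see also \cite{Guo}).

Our first result is a structure theorem which holds in every genus. Write $X_p(K)$ for the trace of $p$-surgery on $K$.

\begin{mainthm}\label{curvethm}
Let $K\subset S^3$ be a nontrivial knot such that $S^3_p(K)$ is a lens space, where $p$ is a positive integer. Let $P$ be the minimal negative-definite linear plumbing bounded by $-S^3_p(K)$. Then, for a suitable gluing,
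\[
Z=X_p(K)\cup P
\]
is diffeomorphic to $S^2\times S^2$ or to a blow-up of $\CP^2$. Moreover, $Z$ has a symplectic form for which $P$ has convex boundary and $X_p(K)$ contains a symplectic sphere of self-intersection $p$ with exactly one singular point, where it is the cone on $K$.
\end{mainthm}

Greene's obstruction studies the \emph{definite} manifold obtained by closing up $-X_p(K)$, and uses only its intersection form. Theorem \ref{curvethm} concerns the opposite orientation, and determines the smooth manifold. For algebraic knots, singular symplectic spheres of this kind were studied by Golla--Starkston \cite{GS}. Here $K$ may be hyperbolic.

The construction behind Theorem \ref{curvethm} needs much less than a lens space. A fibered knot $K$ in a rational homology sphere $Y$ determines a contact structure $\xi_K$ on $Y$. The same knot, viewed in $-Y$, determines a contact structure $\overline\xi_K$ on $-Y$.

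\begin{defn}
A fibered knot $K\subset Y$ is \emph{doubly fillable} if $(Y,\xi_K)$ and $(-Y,\overline\xi_K)$ are both strongly symplectically fillable.
\end{defn}

\begin{mainthm}\label{ruledthm}
Let $K$ be a doubly fillable knot in a rational homology sphere $Y$, and let $X_+$ and $X_-$ be strong fillings of $(Y,\xi_K)$ and $(-Y,\overline\xi_K)$. Let $\widetilde Z$ be obtained from $X_+\cup_Y X_-$ by surgery on the loop $K$. Then $\widetilde Z$ is a symplectic rational surface, containing rescaled copies of $X_+$ and $X_-$, and the belt sphere of the surgery is a fiber of a ruling. In particular, $X_+$ and $X_-$ are negative definite.
\end{mainthm}

\subsection{Applications to Floer simple knots}

A knot $K$ in a lens space $L$ is \emph{Floer simple} if $\dim\HFK(L,K)=|H_1(L)|$. The \emph{simple} knots, which are drawn on the standard genus-one Heegaard diagram, have this property. A conjecture arising from work of Hedden and Rasmussen \cite{Hed,Ras} asserts that there are no others. It implies the Berge conjecture.

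Write $L$ as the boundary of the linear plumbing with weights $-a_1,\dots,-a_n$, where each $a_j\geq 2$. Let $B_i\subset L$ be the boundary of a disk fiber over the $i$-th sphere, and let $Q$ be the intersection matrix. Set
\[
f_i=-(Q^{-1})_{ii}.
\]

\begin{mainthm}\label{rigidthm}
Suppose that $f_i<1$, which is always the case when $a_i\geq 3$. If $K\subset L$ is a fibered Floer simple knot homologous to $B_i$, then a diffeomorphism of $L$ carries $K$ to $B_i$. In particular, $K$ is simple.
\end{mainthm}

Baker's theorem \cite{Bak06} applies to knots of rational genus below roughly $1/4$. The rational genera of the knots in Theorem \ref{rigidthm} come arbitrarily close to $1/2$, and these knots need not have a homology sphere surgery.

\subsection{Applications to torus knots}

When there is such a surgery, we recover a knot in $S^3$ from the homology class of its dual.

\begin{cor}\label{toruscor}
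Let $a,b\geq 2$ be coprime and let $p=ab+1$. Suppose that an orientation-preserving diffeomorphism $S^3_p(K)\to S^3_p(T(a,b))$ takes the homology class of one dual knot to that of the other, up to sign. Then $K=T(a,b)$.
\end{cor}

These results fall short of the Berge conjecture. Theorem \ref{curvethm} applies to all knots with lens space surgeries, but does not identify them. Theorem \ref{rigidthm} identifies the knot, but only in classes whose simple representative is a torus knot.

\subsection{Outline of the proofs}

Let $M$ be the exterior of a fibered knot. The product $M\times I$ has a symplectic form for which \emph{both} ends are concave. In Section \ref{ruledsec} we complete it by a toric piece, which contains a symplectic sphere of square zero. McDuff's theorem then gives Theorem \ref{ruledthm}. In Section \ref{surgerysec} we find a standard $S^3$ in the middle of this cobordism, which gives Theorem \ref{curvethm}.

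Theorem \ref{rigidthm} is proved in Section \ref{rigidsec}. We take $X_+$ to be a resolution of a cyclic quotient singularity and stretch the neck along $L$. An exceptional section of the ruling is forced to cross $L$ along $K$. Its lower half is a ribbon concordance between $B_i$ and $K$, and such a concordance forces the two knots to agree.

Several of the ingredients have earlier sources. Attaching symplectic handles along a binding goes back to Gay \cite{Gay} and Eliashberg \cite{Eli04}, and we use toric pictures as in Symington \cite{Sym}. Symplectic caps for transverse knots were studied by Etnyre--Golla \cite{EG}. The final step adapts Gordon's argument \cite{Gor}; see also \cite{Bak16} for the related rigidity of tight fibered knots. To our knowledge, filling an open book and its mirror simultaneously is new.

\section{Background}

\subsection{Rational open books}

Let $K$ be an oriented knot of order $r$ in a rational homology sphere $Y$. Let $M$ be its exterior, and put $T=\partial M$. We call $K$ \emph{fibered} if there is a fibration $\pi:M\to\rr/\zz$. We take the fiber $\Sigma$ to be connected and $\pi$ to be linear near $T$. Let $\mu\in H_1(T)$ be the meridian, so that $d\pi(\mu)=r$, and let $\lambda$ be the class of an oriented component of $\partial\Sigma$.

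A contact form $\alpha$ is \emph{supported} by $K$ if $\alpha$ is positive on $K$ and $d\alpha$ is positive on the pages.

\begin{thm}[\cite{BEV}, \cite{BE}]\label{openbookthm}
There is a supported contact form which is torus-invariant near $K$. Its kernel $\xi_K$ is unique up to isotopy. The rational self-linking number of the binding is $\slk(K)=-\chi(\Sigma)/r$.
\end{thm}

\subsection{Floer simple knots}

We use the following results, with coefficients in $\zz/2\zz$.

\begin{thm}\label{floerthm}
\leavevmode
\begin{enumerate}
\item (Hedden--Plamenevskaya \cite{HP}) If $K\subset Y$ is fibered, then the lowest nonzero level of the knot filtration on $\widehat{\mathit{CF}}(-Y)$ has one-dimensional homology. The image of its generator in $\HF(-Y)$ is the contact invariant $c(\xi_K)$.
\item (Ni--Wu \cite{NW}) If $K$ is Floer simple in an L-space, then the Alexander grading of the generator in a given $\mathrm{Spin}^c$ structure depends only on that structure and on $[K]$. So does the rational genus of $K$.
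\item (Rasmussen--Rasmussen \cite{RR}) If a knot exterior has two L-space fillings, then every slope in the arc between them which misses $\lambda$ is an L-space slope. The core of each filling in the interior of this arc is Floer simple.
\item (Hedden \cite{Hed}) A Floer simple knot in a lens space which is one-bridge with respect to the Heegaard torus is simple.
\end{enumerate}
\end{thm}

\begin{thm}[Giroux \cite{Gir}, Honda \cite{Hon}]\label{lensthm}
Every tight contact structure on a lens space is filled by a Stein structure on the minimal negative-definite linear plumbing. Two tight contact structures with the same $\mathrm{Spin}^c$ structure are isotopic.
\end{thm}

\begin{lem}\label{filllem}
A fibered Floer simple knot in a lens space is doubly fillable, by linear plumbings. If two such knots are homologous, then they support isotopic contact structures and their pages have the same Euler characteristic.
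\end{lem}

\begin{proof}
For a Floer simple knot, the spectral sequence from $\HFK$ to $\HF$ collapses, in both orientations of the ambient manifold. By Theorem \ref{floerthm}(1), both contact invariants are nonzero. Both contact structures are therefore tight, and Theorem \ref{lensthm} provides the fillings.

For homologous knots, Theorem \ref{floerthm}(2) shows that the rational genera agree and that the lowest generators lie in the same $\mathrm{Spin}^c$ structure. This is the $\mathrm{Spin}^c$ structure of the supported contact structure, so Theorem \ref{lensthm} applies again.
\end{proof}

\subsection{Rational surfaces}

\begin{thm}\label{mcduffthm}
\leavevmode
\begin{enumerate}
\item (McDuff \cite{McD}) A closed connected symplectic 4-manifold containing an embedded symplectic sphere $F$ of square zero is a blow-up of an $S^2$-bundle over a surface, with $F$ as a fiber.
\item (Eliashberg \cite{Eli90}, McDuff \cite{McD}) A strongly fillable contact structure on $S^3$ is standard, and each of its strong fillings is diffeomorphic to a blow-up of $B^4$.
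\item (Liu \cite{Liu}, McDuff \cite{McD}) If some blow-up of a closed symplectic 4-manifold is diffeomorphic to a rational surface, then the manifold is itself a rational surface.
\end{enumerate}
\end{thm}

An \emph{exceptional class} is the class of an embedded symplectic sphere of square $-1$. Such a class has a stable genus-zero representative for every tame almost complex structure, and distinct exceptional classes intersect nonnegatively.

\subsection{The knots $B_i$}\label{curvettesec}

The linear plumbing bounded by $L$ is the minimal resolution $X$ of a cyclic quotient singularity, with exceptional curves $C_1,\dots,C_n$. The complex tangencies define a contact structure $\xican$ on $L$. The knot $B_i$ is the link of any small holomorphic disk meeting the exceptional divisor once, transversely, in $C_i$.

Let $q_j$ and $r_j$ be the absolute determinants of the parts of the chain strictly to the left and to the right of $C_j$, with $q_0=r_{n+1}=0$. Expanding the determinant along the $i$-th row gives
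\begin{equation}\label{feq}
f_i=\frac{q_ir_i}{|H_1(L)|}=\left(a_i-\frac{q_{i-1}}{q_i}-\frac{r_{i+1}}{r_i}\right)^{-1}.
\end{equation}
Both fractions on the right are less than one. Hence $f_i<1$ when $a_i\geq3$.

\begin{lem}\label{curvettelem}
The knot $B_i$ is fibered and supports $\xican$. If $f_i<1$, then $B_i$ is Floer simple and simple.
\end{lem}

\begin{proof}
The circle subgroup of the torus action on $X$ which fixes $C_i$ pointwise acts on $L$ as a Reeb flow for $\xican$. The knot $B_i$ is a regular orbit, and lies on a Heegaard torus. Its exterior is Seifert fibered, and fibers over the circle with horizontal pages. This proves the first statement.

Changing $a_i$ to $a_i\pm1$ is an integral surgery on $B_i$. The two resulting chains have determinants $|H_1(L)|(1\pm f_i)$, up to the same sign. If $f_i<1$, both bound L-spaces, and the arc of slopes between them through the meridian misses $\lambda$. Now apply Theorem \ref{floerthm}(3) and (4).
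\end{proof}

\section{A cobordism with two concave ends}\label{ruledsec}

The goal of this section is to prove Theorem \ref{ruledthm}. Fix a fibered knot $K\subset Y$ and a framing of $K$.

\begin{prop}\label{cobprop}
Let $W$ be obtained from $Y\times[0,1]$ by surgery on $K\times\{1/2\}$ with the induced framing. Then $W$ has a symplectic form with the following properties.
\begin{enumerate}
\item Both ends are concave. They are $(Y,\xi_K)$ and $(-Y,\overline\xi_K)$.
\item The belt sphere $F$ is symplectic and has square zero.
\item There is a symplectic disk $D$ which meets $F$ once, positively and orthogonally. Its boundary is the knot $K$ in the first end, near which $D$ is tangent to the Liouville field. The normal framing of $D$ is the given framing of $K$.
\item For the contact form on the first end, $K$ is a Reeb orbit with positive irrational rotation number relative to the pages. There are no other closed orbits near $K$, and away from $K$ the Reeb field is positively transverse to the pages.
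\end{enumerate}
\end{prop}

\begin{proof}
Let $\beta$ be the restriction to $M$ of a supported contact form, invariant near $T$. Let $\kappa$ be the linear 1-form on $T$ with $\kappa(\mu)=0$ and $\kappa(\lambda)=1$. Adding a function times $d\pi$ to $\beta$ does not change its restriction to the pages. We may therefore assume that $\beta=h\kappa$ near $T$, where $h$ is a collar coordinate increasing to a value $h_0$ on $T$. Stokes' theorem gives $h_0>0$.

Choose $C>0$ so that, for $|t|\geq C$, the form $\beta+t\,d\pi$ is a contact form whose sign is the sign of $t$. On $[-C,C]\times M$, with first coordinate $s$, put
\[
\omega=d\beta+ds\wedge d\pi .
\]
This form is symplectic. Near $[-C,C]\times T$ it equals $dh\wedge\kappa+ds\wedge d\pi$, so it is toric, with moment map
\[
\eta=h\kappa+s\,d\pi\in H^1(T;\rr).
\]

\medskip\noindent\textbf{Step 1: the toric piece.}
Let $\ell\in H_1(T)$ be the framing curve, oriented so that $\kappa(\ell)>0$. Extend $\omega$ by the same formula over $\Pi\times T$, where $\Pi$ is the region in the $(s,h)$-plane above $[-C,C]\times\{h_0\}$ which is bounded by the following curves.
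\begin{itemize}
\item A smooth arc $\sigma$ from $(-C,h_0)$ to a point $(-2C,h_1)$. Along $\sigma$ we require $h'>0$ and $s'\leq0$. The arc is vertical near its first endpoint, and straight with $s'<0$ near its second.
\item The reflection of $\sigma$ in the $h$-axis.
\item The two vertical edges $s=\pm2C$, for $h\geq h_1$.
\item A top edge $\eta(\ell)=H$, where $H\geq C$ is so large that this edge lies above $h=h_1$.
\end{itemize}
Since $\eta(\mu)=rs$ is constant on the vertical edges, we may collapse the circles in the class $\mu$ over them. Over the top edge we collapse the circles in the class $\ell$. The classes $\mu$ and $\ell$ form a basis of $H_1(T)$, so the result is a smooth symplectic manifold.

The preimage $F$ of the top edge is a symplectic sphere. The two adjacent edges are parallel, so $F$ has a neighborhood $S^2\times D^2$. Removing this neighborhood leaves the exterior of $K\times\{1/2\}$ in $Y\times[0,1]$. Thus the manifold is $W$, and (2) holds. We let $D$ be the preimage of the left vertical edge.

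\medskip\noindent\textbf{Step 2: the ends.}
Consider the primitives
\[
\Lambda_+=\beta+(s+2C)\,d\pi,\qquad \Lambda_-=\beta+(s-2C)\,d\pi
\]
of $\omega$, where $\beta=h\kappa$ over $\Pi$. The form $\Lambda_+$ vanishes on $\mu$ along the left edge, so it is smooth near the left end of $W$. Let $V$ be its Liouville field. On a slice $\{s\}\times M$ we have
\[
\Lambda_+\wedge d\Lambda_+=ds(V)\,d\pi\wedge d\beta .
\]
Since $\beta+C\,d\pi$ is a positive contact form, $V$ points into $W$ along $\{-C\}\times M$. Over $\Pi$, the field $V$ is radial from the point $(-2C,0)$. It is tangent to the left edge, and it points into $\Pi$ along $\sigma$ because
\[
(s+2C)h'-hs'>0 .
\]
So the left end is concave.

This end is $M$ with $\mu$ filled in, which is $Y$. The form $d\Lambda_+$ is positive on the pages, since it restricts to $d\beta$ on $M$ and since $h'>0$ along $\sigma$. The form $\Lambda_+$ is positive on the core $K$, since $h_1>0$. Hence the contact structure is $\xi_K$. The same argument with $\Lambda_-$, which restricts to the negative contact form $\beta-C\,d\pi$ on $\{C\}\times M$, shows that the right end is concave and equal to $(-Y,\overline\xi_K)$. This proves (1) and (3).

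Finally, the Reeb field $R$ over $\sigma$ is tangent to the tori and satisfies $h'\kappa(R)+s'd\pi(R)=0$. Near $K$ the ratio $d\pi(R)/\kappa(R)=-h'/s'$ is therefore a positive constant. Choosing it to be irrational gives (4).
\end{proof}

Since $Y$ is a rational homology sphere, any surface in $W$ with boundary on $\partial W$ can be closed up by rational Seifert surfaces. We write $\widehat D\in H_2(W;\qq)$ for the class obtained in this way from $D$.

\begin{proof}[Proof of Theorem \ref{ruledthm}]
After rescaling $X_\pm$ and inserting pieces of symplectizations, we may glue them to the ends of $W$. This gives a symplectic form on $\widetilde Z=X_+\cup W\cup X_-$. By Theorem \ref{mcduffthm}(1), $\widetilde Z$ is a blow-up of an $S^2$-bundle with fiber $F$.

Suppose that the base had positive genus. Then a nonzero multiple of the Poincar\'e dual of $F$ would be a product of two classes in $H^1(\widetilde Z;\qq)$. Such a product vanishes on $W$, because $H^1(W;\qq)=0$. This contradicts $F\cdot\widehat D=1$. So $\widetilde Z$ is rational, and $b^+(\widetilde Z)=1$.

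The classes $F$ and $\widehat D$ span an indefinite subspace which is orthogonal to $H_2(X_\pm;\qq)$. The forms on $H_2(X_\pm;\qq)$ are nondegenerate, so they are negative definite.
\end{proof}

\section{Lens space surgeries}\label{surgerysec}

\begin{proof}[Proof of Theorem \ref{curvethm}]
The knot $K$ is an L-space knot, so it is fibered \cite{Ni}, and all slopes in $[2g-1,\infty]$ are L-space slopes. By \cite{Gre15} we have $p>2g-1$. Hence the dual knot $K'\subset S^3_p(K)$ is Floer simple, by Theorem \ref{floerthm}(3). By Lemma \ref{filllem} it is doubly fillable, and we may take $X_-=P$.

Let $m$ be the meridian of $K$ in $S^3$. Then $d\pi(m)=1$, and the meridian of $K'$ is $\mu=pm+\lambda$. Since $\kappa(m)=-1/p$, we may run the construction of Proposition \ref{cobprop} for $K'$ with $\ell=-m$. The top edge of $\Pi$ then lies on the line $s+H=h/p$.

Consider the hypersurface $N=\{s=0\}\subset W$. It is $M$ with $m$ filled in, so $N=S^3$, and $N\cap F=K$. The primitive
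\[
\Lambda_0=\beta+(s+H)\,d\pi
\]
of $\omega$ vanishes on $m$ along the top edge, so it is smooth near $N$. Its Liouville field points toward increasing $s$ along $N$. On $M$ this holds because $H\geq C$. Over $\Pi$ it holds because the field is radial from $(-H,0)$. This field is also tangent to $F$, and $\Lambda_0$ is positive on $K$.

It follows that $X_+\cup\{s\leq0\}$ is a strong filling of $N$. By Theorem \ref{mcduffthm}(2), it is diffeomorphic to a blown-up ball, and $N$ carries the standard contact structure. Replace this filling by a star-shaped domain $B\subset\rr^4$ with the same boundary contact form. We obtain a closed symplectic manifold
\[
Z=B\cup\{s\geq0\}\cup P,
\]
some blow-up of which is diffeomorphic to $\widetilde Z$. Theorem \ref{ruledthm} and Theorem \ref{mcduffthm}(3) show that $Z$ is rational.

The region $\{s\geq 0\}$ of $W$ is a collar on $S^3$ together with the 4-ball over the upper right corner of $\Pi$. This ball is a 2-handle with core $F\cap\{s\geq0\}$, attached along $K$ with framing $p$. Hence $B\cup\{s\geq0\}=X_p(K)$. The core is a symplectic disk, tangent to the Liouville field near $N$. Its union with the radial cone on the transverse knot $K$ in $B$ is the required singular sphere.
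\end{proof}

\section{Sections of the ruling and ribbon concordance}\label{rigidsec}

This section proves Theorem \ref{rigidthm}. Write $B=B_i$ and $f=f_i<1$, and let $K$ be as in the theorem. By Lemmas \ref{filllem} and \ref{curvettelem}, we may assume that $\xi_K=\xican$. The pages of $K$ and $B$ have the same Euler characteristic, so Theorem \ref{openbookthm} gives
\begin{equation}\label{sleq}
\slk(K)=\slk(B).
\end{equation}
Form $\widetilde Z=X_+\cup W\cup X_-$, where $X_+$ is the resolution $X$ of subsection \ref{curvettesec} and $X_-$ is given by Lemma \ref{filllem}. The curves $C_j$ are symplectic.

\subsection{An exceptional class}

Let $v\in H_2(X_+,L)$ be the class of the disk bounded by $B$, and let $\widehat v$ be the corresponding rational closed class. Then $v\cdot C_j=\delta_{ij}$ and $\widehat v^{\,2}=-f$. Since $K$ is homologous to $B$, the class $v$ is also represented by a surface bounded by $K$. Adding $D$ to this surface gives a class $S\in H_2(\widetilde Z;\zz)$ with
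\[
S=\widehat D+\widehat v,\qquad S\cdot F=1,\qquad S\cdot C_j=\delta_{ij}.
\]
Changing the framing of $K$ by one changes $\widehat D^2$ by one. We choose the framing so that $S^2=-1$. Then
\begin{equation}\label{negeq}
S\cdot\widehat D=\widehat D^2=f-1<0 .
\end{equation}

\begin{lem}\label{exclem}
The class $S$ is exceptional.
\end{lem}

\begin{proof}
Adjunction for symplectic disks with transverse boundary gives
\[
c_1(\widehat v)-\widehat v^{\,2}=1+\slk(B),\qquad c_1(\widehat D)-\widehat D^2=1-\slk(K).
\]
By \eqref{sleq}, we have $c_1(S)-S^2=2$.

Present $\widetilde Z$ as a blow-up of a ruled surface, with exceptional classes $E_j$ in the fibers, and write $S=S_0-\sum m_jE_j$. Since $S_0\cdot F=1$, the class $S_0$ is a section class and satisfies $c_1(S_0)-S_0^2=2$. It follows that $\sum m_j(m_j-1)=0$, so each $m_j$ is $0$ or $1$. Since $S^2=-1$, exactly $S_0^2+1$ of the $m_j$ are equal to $1$. Thus $S$ is the class of the proper transform of a section through $S_0^2+1$ generic points.
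\end{proof}

\subsection{Stretching the neck}

Let $\alpha$ be the contact form on the first end of $W$. After a small perturbation away from $K$, we may assume that $\alpha$ is nondegenerate and that Proposition \ref{cobprop}(4) still holds.

Identify $X_+\setminus\bigcup C_j$ with an interval times $L$, in such a way that the complex tangencies on each level are $\xican$. Let $\rho$ denote the interval coordinate. Choose an almost complex structure $J$ on $X_+$ with the following properties:
\begin{itemize}
\item it is the given integrable structure on a neighborhood $U$ of $\bigcup C_j$, bounded by a level of $\rho$;
\item it is cylindrical for $\alpha$ near $\partial X_+$;
\item on each level of $\rho$ its complex tangencies are $\xican$, on which it is tamed by $d\alpha$.
\end{itemize}
All levels of $\rho$ are then strictly $J$-convex. For a sufficiently convex increasing function $\varphi$, the form $-dd^{\mathbb C}(\varphi\circ\rho)$ tames $J$. We use this form on $X_+$, modified inside $U$ to be K\"ahler. Extend $J$ to a tame structure on $\widetilde Z$ for which $D$ and $F$ are holomorphic.

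Insert a neck of length $k$ along $L$, and extend $\rho$ over it. Perturb the resulting structure, outside $U\cup F$, to a generic structure $J_k$. We take the perturbations so small that they tend to zero and that the levels of $\rho$ remain strictly convex. By genericity, every simple $J_k$-holomorphic sphere other than the $C_j$ has $c_1\geq1$, and hence has square at least $-1$.

\begin{lem}\label{spherelem}
The class $S$ is represented by an embedded $J_k$-holomorphic sphere $S_k$.
\end{lem}

\begin{proof}
By Lemma \ref{exclem} there is a stable representative. Every holomorphic curve meets $F$ nonnegatively, and $S\cdot F=1$. So exactly one component $S'$ has $S'\cdot F=1$, and it has multiplicity one. Put $R=S-S'$. Each component of $R$ is orthogonal to $F$, and therefore has nonpositive square. It is one of the $C_j$, an exceptional sphere, or a positive multiple of $F$. Each of these meets $S$ nonnegatively. Now
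\[
-1=S^2=S'^2+2\,S\cdot R-R^2,
\]
where $S'^2\geq-1$, $S\cdot R\geq0$ and $R^2\leq0$. Hence $R^2=0$ and $S\cdot R=0$. The first equation says that $R$ is a multiple of $F$, and the second then gives $R=0$. The sphere $S'$ is embedded by adjunction.
\end{proof}

\begin{lem}\label{necklem}
For some large $k$, the sphere $S_k$ meets a level of the neck transversely in a single circle, which is isotopic to $K$.
\end{lem}

\begin{proof}
By SFT compactness \cite{BEHWZ}, a subsequence of the $S_k$ converges to a holomorphic building. Consider its upper level, which lies in the completion of $W\cup X_-$. Let $d\geq 0$ be the total degree of the components covering the completed disk $D$, and let $u_1,\dots,u_l$ be the other components.

Truncate $u_j$ far down its negative ends, and call the resulting boundary link $\Gamma_j\subset L$. Then
\[
\widehat u_j\cdot\widehat D=u_j\cdot D+\lk(\Gamma_j,K).
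\]
The first term is nonnegative by positivity of intersections. We claim that each component of $\Gamma_j$ links $K$ positively. For an end at an orbit other than a cover of $K$, this holds because the Reeb field is positively transverse to the pages. Let $\theta>0$ be the rotation number of $K$ relative to the pages. A negative end at the $b$-fold cover of $K$ winds around $K$ at least $b\theta$ times relative to the pages, by the asymptotic winding bound of \cite{HWZ}. This proves the claim. So $\widehat u_j\cdot\widehat D\geq0$, with strict inequality if $u_j$ has an end.

The class $\widehat D$ is orthogonal to the lower levels of the building. Therefore \eqref{negeq} gives
\[
\widehat D^2=S\cdot\widehat D=d\,\widehat D^2+\sum_j\widehat u_j\cdot\widehat D .
\]
Since $\widehat D^2<0$, we must have $d\geq1$. On the other hand,
\[
1=S\cdot F=d+\sum_j u_j\cdot F\geq d .
\]
Thus $d=1$, and no $u_j$ has an end. The upper level has exactly one end, which is a simple end at $K$. The lemma follows from the convergence of $S_k$ to this level.
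\end{proof}

\begin{prop}\label{ribbonprop}
There is a concordance in $[0,1]\times L$, from $B$ at the bottom to $K$ at the top, with no local maxima.
\end{prop}

\begin{proof}
The circle in Lemma \ref{necklem} cuts $S_k$ into two disks. Let $\Delta$ be the lower one. Since $S\cdot C_j=\delta_{ij}$, the disk $\Delta$ meets the exceptional divisor exactly once, transversely, in $C_i$. The structure $J_k$ is integrable there. So $\Delta$ meets a level close to the divisor in a copy of $B$, and the part of $\Delta$ above this level is an annulus.

The levels of $\rho$ are strictly convex. Hence a convex increasing function of $\rho$ is strictly subharmonic on this annulus. After a small perturbation, $\rho$ is a Morse function on the annulus with no local maxima.
\end{proof}

\subsection{The proofs of Theorem \ref{rigidthm} and Corollary \ref{toruscor}}

\begin{proof}[Proof of Theorem \ref{rigidthm}]
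Let $V$ be the exterior of the concordance in Proposition \ref{ribbonprop}, and let $M_B$ and $M_K$ be the two knot exteriors. Then $V$ is a homology cobordism. It is built from $M_B$ by attaching equally many 1-handles and 2-handles, and from $M_K$ by attaching 2-handles and 3-handles. It follows that $\pi_1(M_K)\to\pi_1(V)$ is surjective. The map $\pi_1(M_B)\to\pi_1(V)$ is injective, by \cite[Lemma 3.1]{Gor} and its extension to ribbon homology cobordisms in \cite{DLVW}.

Pass to the infinite cyclic covers, and call their fundamental groups $N_B$, $N_K$ and $N_V$. The groups $N_B$ and $N_K$ are free of the same rank $e$, because the pages have the same Euler characteristic. The cellular chain complex of $(\widetilde V,\widetilde M_B)$ over $\qq[t^{\pm1}]$ is given by a single square matrix. This matrix is invertible at $t=1$, so it is injective, and $H_2(\widetilde V,\widetilde M_B;\qq)=0$. Since $\widetilde M_B$ is homotopy equivalent to a graph, we conclude that
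\[
H_2(\widetilde V;\qq)=0\qquad\text{and}\qquad\dim H_1(\widetilde V;\qq)\geq e .
\]
Thus $H_2(N_V;\qq)=0$, and the surjection $N_K\to N_V$ is an isomorphism on rational first homology. By Stallings' theorem \cite{Sta}, its kernel lies in every term of the rational lower central series of $N_K$. These terms have trivial intersection in a free group. Hence $\pi_1(M_K)\to\pi_1(V)$ is an isomorphism.

We now have an injection $\pi_1(M_B)\to\pi_1(M_K)$. Since $M_K$ is aspherical, it is induced by a map $M_B\to M_K$. On the boundary we may take this map to be the homeomorphism given by the concordance, which preserves $\mu$ and $\lambda$.

If $e=0$, then both exteriors are solid tori, and the boundary homeomorphism extends. Otherwise $\pi_1(M_B)$ is nonabelian, and Waldhausen's theorem \cite{Wal} shows that the map is homotopic rel boundary to a covering. The covering has degree one on the boundary, so it is a homeomorphism. In both cases we obtain a diffeomorphism of $L$ carrying $B$ to $K$. In particular $K$ lies on a Heegaard torus, so it is simple by Theorem \ref{floerthm}(4).
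\end{proof}

\begin{proof}[Proof of Corollary \ref{toruscor}]
The exceptional divisor of the minimal embedded resolution of $x^a=y^b$ is a chain with a single $(-1)$-curve $E$. The two sides of $E$ have determinants $a$ and $b$. Blow up the point where $E$ meets the proper transform, and then remove a neighborhood of the proper transform. What remains is the plumbing on the same chain, with $E$ now of square $-2$. Its boundary is $S^3_{ab+1}(T(a,b))$, and the dual knot bounds a disk fiber over $E$. By \eqref{feq}, the corresponding number $f_i$ is $ab/(ab+1)<1$.

The knot $K$ is nontrivial, since its dual is homologous to a Floer simple knot of positive genus. As in the proof of Theorem \ref{curvethm}, its dual is fibered and Floer simple. Theorem \ref{rigidthm} shows that $K$ and $T(a,b)$ have homeomorphic exteriors, so $K$ is $T(a,b)$ or its mirror. The mirror has no positive L-space surgery.
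\end{proof}

\end{document}
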